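\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\,d}
\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dvol}{d\mathrm{vol}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}

\title{{\Large\bf Explicit Eigenfunctions and Scarring for Mixing Geodesic Flows}}
\author{Claude}
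\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a closed hyperbolic surface and let $B$ be a closed locally symmetric space of non-negative curvature, such as a round sphere or a flat torus. We write down a family of smooth metrics on $\Sigma\times B$ whose geodesic flows are mixing and for which every eigenfunction of $B$ is an exact eigenfunction. No member of the family has to be excluded. In every dimension $d\geq3$ this gives a mixing manifold with eigenfunctions of constant modulus that are scarred in phase space but not in physical space, which is impossible on surfaces. For $d\geq4$ it gives mixing manifolds with polynomially growing multiplicities and sup norms. It also gives a mixing three-dimensional Riemannian billiard whose bouncing-ball modes are exact.

The eigenfunctions come from letting the metric of $\Sigma$ depend on the point of $B$ while its area form stays fixed. The work is to prove mixing, which we do by a Hopf argument for a flow whose partial hyperbolicity degenerates on the set that carries the eigenfunctions.
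\end{abstract}

\section{Introduction}

Let $(M,G)$ be a closed connected Riemannian manifold of dimension $d$, with its volume normalized to have total mass one. We consider sequences of eigenfunctions
\[
-\Delta_Gu_j=\lambda_j^2u_j,\qquad \|u_j\|_{L^2(M)}=1,\qquad \lambda_j\to\infty .
\]
In the terminology of Li and Liu \cite{LiLiu}, such a sequence is \emph{physically equidistributed} if $|u_j|^2\dvol$ converges weakly to $\dvol$, and \emph{physically scarred} otherwise. Its distribution in phase space is recorded by its semiclassical measures, which are probability measures on $S^*M$ invariant under the geodesic flow $\varphi_t$. Quantum unique ergodicity (QUE) means that the Liouville measure $\mu$ is the only semiclassical measure. The flow is \emph{mixing} if $\mu(A\cap\varphi_tA')\to\mu(A)\mu(A')$ as $t\to\infty$ for all measurable $A,A'$. Mixing implies ergodicity.

When the flow is ergodic, a density-one subsequence of any eigenbasis equidistributes in phase space \cite{Shnirelman,CdV,Zelditch}. Rudnick and Sarnak \cite{RS} conjectured that there are no exceptional sequences in negative curvature. Hassell \cite{Hassell} showed that ergodicity alone does not exclude them: QUE fails for almost every Bunimovich stadium and, by an appendix written with Hillairet, for almost every member of any family of partially rectangular surfaces. Li and Liu \cite{LiLiu} proved that almost every stadium is physically scarred, answering a question of Tao \cite{Tao} for those tables. Li and Zworski \cite{LiZworski} found eigenfunctions concentrating on the bouncing-ball orbits for almost every horizontal stretching of a stadium. Han \cite{Han} proved that on ergodic surfaces, and on every stadium, a sequence that is physically equidistributed is also equidistributed in phase space.

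The existence results above find their eigenfunctions by averaging over a parameter. They discard a null set of parameters that cannot be located, and they give no formula for an eigenfunction. They are also two-dimensional, since they use the fact that a spectral window of bounded length contains boundedly many eigenvalues on average. It is therefore natural to ask how regular the exceptional eigenfunctions of a given chaotic system can be. We show that they can be the eigenfunctions of a sphere or a torus, with no error term.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a closed oriented hyperbolic surface. Let $B$ be a closed connected locally symmetric space of positive dimension and non-negative sectional curvature, and let $\pi:M=\Sigma\times B\to B$ be the projection. There is $\delta>0$ such that every metric $G=e^{2\psi(b)}g_b+g_B$ on $M$ given by \eqref{eq:metric} and satisfying \eqref{eq:small} has the following properties.
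\begin{enumerate}[label=\textnormal{(\alph*)}]
\item The geodesic flow of $G$ is mixing.
\item $\Delta_G(u\circ\pi)=\bigl(\Delta_Bu+2\langle\nabla\psi,\nabla u\rangle\bigr)\circ\pi$ for all $u\in C^\infty(B)$.
\end{enumerate}
In particular, taking $\psi=0$, every $C^\infty$ neighbourhood of the product metric contains a metric with mixing geodesic flow for which each eigenfunction of $B$ lifts to an eigenfunction of $M$ with the same eigenvalue.
\end{theorem}

\begin{corollary}\label{cor:main}
Each of the following occurs on a smooth closed manifold of dimension $d$ with mixing geodesic flow.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item For $d\geq3$: there are eigenfunctions $u_n$ with eigenvalue $n^2$ and $|u_n|\equiv1$ whose semiclassical measure is carried by a set of Liouville measure zero.
\item For $d\geq3$: there is a physically scarred sequence of real eigenfunctions.
\item For $d\geq4$: the eigenvalues $\lambda_n^2=n(n+d-3)$ have multiplicity at least $c\lambda_n^{d-3}$. Their eigenspaces contain a normalized sequence with sup norms at least $c\lambda_n^{(d-3)/2}$, and another whose whole mass concentrates on a three-dimensional submanifold.
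\item For $d\geq4$: there is a sequence of real eigenfunctions, each with exactly two nodal domains.
\end{enumerate}
Moreover, there is a smooth metric on $\Sigma\times[0,\pi]$ with mixing billiard flow for which the bouncing-ball modes $\sin(nb)$, $b\in[0,\pi]$, $n\geq1$, are exact Dirichlet eigenfunctions.
\end{corollary}

Part (a) shows that the passage from phase-space scarring to physical-space scarring, found in \cite{LiLiu,Han}, fails in every dimension above two. The multiplicities in (c) are not caused by symmetry: an ergodic geodesic flow admits no non-zero Killing field, so the isometry group is finite.

Part (b) of the theorem is elementary. For $\psi=0$ it is an instance of Watson's theorem \cite{Watson} that a Riemannian submersion with minimal fibres intertwines the Laplacians. The point is that this structure is compatible with mixing. Kelmer \cite{Kelmer} found an analogous scarring on invariant submanifolds for perturbed quantum cat maps. Ergodic metrics on product manifolds were constructed by Burns and Gerber \cite{BG} and by Burns, Gedeon and Ruan \cite{BGR}, and partially hyperbolic geodesic flows by Carneiro and Pujals \cite{CP}. Here the metric must also have the special form in the theorem.

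The proof of mixing follows the accessibility scheme of Grayson, Pugh and Shub \cite{GPS} and Burns and Wilkinson \cite{BW}. Their theorems do not apply directly, because our expansion rate tends to zero near the geodesics orthogonal to the fibres. We therefore prove the required statement about density points from the beginning. We use weak limits as in Babillot \cite{Babillot} and Coud\`ene \cite{Coudene}, and we connect different points by scattering maps along homoclinic geodesics, a device from the study of Arnold diffusion \cite{DLS}.

Section~\ref{sec:metrics} defines the metrics, and Section~\ref{sec:linear} constructs the stable and unstable directions. Section~\ref{sec:transport} shows that the local values of a weak limit are transported along these directions. Section~\ref{sec:proof} connects all points by such transport and proves the theorem and the corollary.

\section{The metrics}\label{sec:metrics}

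We perturb the metric $g$ of $\Sigma$ in a sequence of small squares. Each square is placed on its own geodesic, so that its effect can be computed separately. Write $U^0,U^-,U^+$ for the generators of the geodesic flow and of the stable and unstable horocycle flows on $S^*\Sigma$. The time-$t$ geodesic flow multiplies $U^\pm$ by $e^{\pm t}$. We identify vectors with covectors by means of $g$ and $g_B$.

Choose a one-holed torus $\Sigma_0\subset\Sigma$ with geodesic boundary, and an oriented simple closed geodesic $\gamma$ in its interior. The components of the preimage of $\Sigma_0$ in the hyperbolic plane are convex. Fix two of them, $\mathcal D^-$ and $\mathcal D^+$. Take two distinct lifts of $\gamma$ in $\mathcal D^+$, running from $\xi^-$ to $\xi^+$ and from $\eta^-$ to $\eta^+$. Let $\eta_n$ be the image of $\eta^+$ under the deck transformation that translates $n$ periods along the first lift. The points $\eta_n$ are distinct, they tend to $\xi^+$, and each is the forward endpoint of a lift of $\gamma$ in $\mathcal D^+$. Let $\eta_*$ be the backward endpoint of a lift of $\gamma$ in $\mathcal D^-$. Let $\gamma_n$ and $\gamma_\infty$ be the projections to $\Sigma$ of the geodesics from $\eta_*$ to $\eta_n$ and to $\xi^+$. They are asymptotic to $\gamma$ in both directions.

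Outside a compact arc, the lift of $\gamma_\infty$ runs in the interiors of $\mathcal D^\pm$. By convexity the same holds for $\gamma_n$ with $n$ large, and the corresponding compact arcs converge. Pick a point $o\notin\Sigma_0$ through which $\gamma_\infty$ passes exactly once, and a small closed disc $O$ about $o$ that is disjoint from $\Sigma_0$. After discarding finitely many indices, each $\gamma_n$ crosses $O$ exactly once. These chords converge to the chord of $\gamma_\infty$. All the chords are pairwise disjoint, since their lifts share the endpoint $\eta_*$.

We can therefore choose points $o_n\in\gamma_n$ with $o_n\to o$, and numbers $\ell_n\in(0,1)$ with $\ell_n\to0$, as follows. In Fermi coordinates along $\gamma_n$ centred at $o_n$, in which $g=\cosh^2r_2\,dr_1^2+dr_2^2$, the squares
\[
Q_n\coloneqq\{|r_1|\leq\ell_n,\ |r_2|\leq\ell_n\}
\]
lie in $O$ and are pairwise disjoint, and $Q_n$ meets no $\gamma_j$ with $j\neq n$.

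Fix an even function $\chi\in C_c^\infty((-1,1))$ with $\chi\geq0$ and $\chi(0)=\int\chi=1$. Fix real functions $f^1,\dots,f^I\in C^\infty(B)$ whose gradients span $T_bB$ for almost every $b$; the components of an embedding will do. Let $f_n$ run periodically through this list. Given real numbers $a_n$ and a real function $\psi\in C^\infty(B)$, put
\begin{equation}\label{eq:metric}
\begin{gathered}
G\coloneqq e^{2\psi(b)}g_b+g_B,\qquad
g_b\coloneqq\begin{cases}e^{2k_n}\cosh^2r_2\,dr_1^2+e^{-2k_n}dr_2^2&\text{on }Q_n,\\ g&\text{elsewhere,}\end{cases}\\
k_n\coloneqq a_n\,\chi(r_1/\ell_n)\,\chi(r_2/\ell_n)\,f_n(b).
\end{gathered}
\end{equation}
We require
\begin{equation}\label{eq:small}
a_n\neq0,\qquad a_n\ell_n^{-j}\to0\ \text{ for every }j,\qquad \|\psi\|_{C^2}+\sup_n|a_n|\ell_n^{-2}\leq\delta .
\end{equation}
For example, one can take $\psi=0$ and $a_n=\delta e^{-1/\ell_n}$. The second condition makes $G$ smooth. Let $\mathcal S\subset O$ be the closure of the set of points of $\Sigma$ at which $g_b\neq g$ for some $b$. The area form of $g_b$ equals that of $g$, so
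\begin{equation}\label{eq:volume}
\dvol_G\ \text{ is proportional to }\ e^{2\psi}\,\dvol_g\,\dvol_B .
\end{equation}

Write a covector on $M$ as $(p,\zeta)\in T^*\Sigma\times T^*_bB$. Set $\rho\coloneqq|p|_g$, and $v\coloneqq p/\rho\in S^*\Sigma$ when $\rho>0$. The Hamiltonian of the geodesic flow is
\[
\tfrac12\rho^2\bigl(1+\omega(v,b)\bigr)+\tfrac12|\zeta|^2,\qquad \|\omega\|_{C^2(S^*\Sigma\times B)}=O(\delta).
\]
Let $\cX\coloneqq S^*M$. The set $\{\rho=0\}$ is invariant and has measure zero, and we work on its complement $X$. Since the energy determines $\rho$ from the other variables,
\[
X\cong S^*\Sigma\times P,\qquad P\coloneqq\{z=(b,\zeta)\in T^*B:|\zeta|<1\}.
\]
By homogeneity in $p$, the equations of motion on $X$ have the form
\begin{equation}\label{eq:motion}
\dot v=\rho\bigl(U^0+A_1(v,b)\bigr),\qquad \dot\rho=\rho^2A_2(v,b),\qquad \dot b=\zeta,\qquad \dot\zeta=-\tfrac12\rho^2\nabla_b\omega ,
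\end{equation}
where $A_1$ and $A_2$ are $O(\delta)$ in $C^1$. Dots on vectors tangent to $B$ denote covariant derivatives. Over $\Sigma\setminus\mathcal S$ the function $\rho=e^{\psi}(1-|\zeta|^2)^{1/2}$ is conserved, and
\begin{equation}\label{eq:free}
\dot v=e^{-2\psi}\rho\,U^0,\qquad \dot b=\zeta,\qquad \dot\zeta=(1-|\zeta|^2)\nabla\psi .
\end{equation}
The last two equations define a flow $\Phi_t$ on $P$, whose generator we call $V_P$.

\section{Linear estimates}\label{sec:linear}

The motion along $\Sigma$ expands at a rate close to $\rho$. We show that all other rates are a small fraction of this one, uniformly as $\rho\to0$. The natural clock is therefore
\[
s=s(t,x)\coloneqq\int_0^t\rho(x_\tau)\dd\tau,\qquad x_\tau\coloneqq\varphi_\tau x .
\]

For a tangent vector $w$ to $X$, let $y_0U^0+y_-U^-+y_+U^+$ be the variation of $v$, let $\rho m$ be the variation of $\rho$, and let $J$ and $\dot J$ be the variation of $b$ and the covariant variation of $\zeta$. With $\cR$ the curvature tensor of $B$, define
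\[
\mathcal E\coloneqq|\dot J|^2+\langle\cR(J,\zeta)\zeta,J\rangle,\qquad
N^2\coloneqq y_0^2+|J|^2+\frac{m^2}{\delta}+\frac{\mathcal E}{\delta\rho^2},\qquad
\|w\|\coloneqq\max(|y_-|,|y_+|,N).
\]

\begin{lemma}\label{lem:ode}
There is a constant $C_0$, independent of $\delta$, such that the following holds with $\eps\coloneqq C_0\sqrt\delta$. Along every orbit of $D\varphi_t$ over $X$, with primes denoting $d/ds$,
\[
|\rho'|\leq\eps\rho,\qquad |y_+'-y_+|\leq\eps\|w\|,\qquad |y_-'+y_-|\leq\eps\|w\|,\qquad |N'|\leq\eps\|w\| .
\]
\end{lemma}

\begin{proof}
The first bound is contained in \eqref{eq:motion}. Linearizing \eqref{eq:motion} gives
\begin{gather*}
\dot y_\pm=\pm\rho y_\pm+O(\delta\rho\|w\|),\qquad \dot y_0=\rho m+O(\delta\rho\|w\|),\qquad \dot m=O(\delta\rho\|w\|),\\
\ddot J+\cR(J,\zeta)\zeta=O(\delta\rho^2\|w\|).
\end{gather*}
We have $|m|\leq\sqrt\delta N$ and $|\dot J|\leq\mathcal E^{1/2}\leq\sqrt\delta\rho N$. Hence the first three terms of $N^2$ have time derivative $O(\sqrt\delta\rho N\|w\|)$. Since $\cR$ is parallel,
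\[
\dot{\mathcal E}=2\langle\ddot J+\cR(J,\zeta)\zeta,\dot J\rangle+2\langle\cR(J,\zeta)\dot\zeta,J\rangle .
\]
The form $(\zeta_1,\zeta_2)\mapsto\langle\cR(J,\zeta_1)\zeta_2,J\rangle$ is symmetric and non-negative. By the Cauchy--Schwarz inequality the last term is $O(\mathcal E^{1/2}|J||\dot\zeta|)$, and so $\dot{\mathcal E}=O(\mathcal E^{1/2}\delta\rho^2\|w\|)$. Together with $\dot\rho=O(\delta\rho^2)$, this shows that the fourth term of $N^2$ also has derivative $O(\sqrt\delta\rho N\|w\|)$. Dividing by $\rho$ proves the lemma.
\end{proof}

In particular $1/\rho$ grows at most linearly in $t$. Hence $s(t,x)\to\pm\infty$ as $t\to\pm\infty$, locally uniformly on $X$.

Fix a smooth Riemannian metric on the compact manifold $\cX$, with norm $|\cdot|$, connection $\nabla$ and exponential map $\exp$. Vectors at nearby points are compared by parallel transport. From now on $C$ denotes an absolute constant, while $K$ may depend on $G$ and $\delta$. We have $K^{-1}|w|\leq\|w\|\leq K\rho^{-1}|w|$. When a point $x\in X$ and a time $t$ are given, we write $\lesssim$ for an inequality that holds up to a factor
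\[
K\rho(x)^{-C}e^{C\eps|s|},
\]
and $O_*(\cdot)$ for the corresponding error terms. Lemma~\ref{lem:ode} gives
\[
\rho(x_t)^{-1}\lesssim1,\qquad |t|\lesssim1,\qquad |D\varphi_t|\lesssim e^{|s|}.
\]
Only finitely many constants $C$ occur, and we take $\delta$ so small that $C\eps<1/100$ for each of them. One further condition on $\delta$ appears in Lemma~\ref{lem:reach}.

Let $Y^\pm$ be the vector fields $(U^\pm,0)$ on $X\cong S^*\Sigma\times P$. They are bounded. Their covariant derivatives, and those of the one-forms $y_\pm$, are $O(\rho^{-C})$. On $Y^\pm$ we have $m=O(\delta)$, so after enlarging $C_0$ we may assume $N(Y^\pm)\leq\eps$. Define cones
\[
\cK^\pm_\nu\coloneqq\{w:\max(|y_\mp|,N)\leq\nu|y_\pm|\},
\]
and, for $t\geq0$, vector fields
\[
Y_t\coloneqq D\varphi_{-t}(Y^-\circ\varphi_t),\qquad \kappa_t\coloneqq y_-(Y_t),\qquad Z_t\coloneqq Y_t/\kappa_t .
\]

\begin{lemma}\label{lem:splitting}
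There is an invariant splitting $TX=\R Z^-\oplus E^0\oplus\R Z^+$ with the following properties.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $Z^\pm\in\cK^\pm_{3\eps}$ and $y_\pm(Z^\pm)=1$. The vector $Z^-(x)$ is the only one with $y_-=1$ whose forward images all lie in $\cK^-_1$. The same holds for $Z^+$ with backward images.
\item $e^{\pm s}\lesssim|D\varphi_tZ^\pm|\lesssim e^{\pm s}$. The restriction of $D\varphi_t$ to $E^0$, its inverse, and the projections of the splitting have norms $\lesssim1$.
\item For $t\geq0$ we have $\kappa_t\geq e^{(1-\eps)s}$ and $|Z_t-Z^-|\lesssim e^{-s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $3\eps\leq\nu\leq1$. Applying Lemma~\ref{lem:ode} on the boundaries of the cones shows that $\cK_\nu^+$ is forward invariant and $\cK^-_\nu$ is backward invariant. In $\cK_1^\pm$, the derivative $(\log\|w\|)'$ is within $\eps$ of $\pm1$. Outside $\cK^-_1$ it is at least $-\eps$, and outside $\cK^+_1$ it is at most $\eps$. In particular $Z_t\in\cK^-_{3\eps}$ and $\kappa_t\geq e^{(1-\eps)s}$.

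Suppose that $w_1,w_2$ have $y_-=1$ and that their images lie in $\cK_1^-$ up to time $t$. Their difference $w$ has $y_-=0$. If $w\neq0$, then $w$ and its forward images lie outside $\cK_1^-$. Thus
\[
\|w\|\leq e^{\eps s}\|D\varphi_tw\|\leq2e^{-(1-2\eps)s}.
\]
This proves that $Z_t$ converges to a vector $Z^-$ as in (a) and (c). The uniqueness makes the line $\R Z^-$ invariant. Reversing time gives $Z^+$.

The symplectic form $\Omega$ of $T^*M$ is invariant under the flow. In our variables it satisfies
\[
\Omega(w,\tilde w)=\rho\bigl(c\,(y_-\tilde y_+-y_+\tilde y_-)+O(\sqrt\delta N\tilde N)\bigr),
\]
where $c\neq0$ is the value of the differential of the contact form of $S^*\Sigma$ on $(U^-,U^+)$. Hence $|\Omega(Z^\mp,w)|\geq\frac12|c|\rho\|w\|$ for $w\in\cK_1^\pm$. Define
\[
E^0\coloneqq\{w\in TX:\Omega(Z^-,w)=\Omega(Z^+,w)=0\}.
\]
This is an invariant complement to $\R Z^-\oplus\R Z^+$. The coefficient of $Z^\pm$ in a vector $w$ is $\Omega(w,Z^\mp)/\Omega(Z^\pm,Z^\mp)$, which bounds the projections. A non-zero vector of $E^0$ lies in neither cone, so $|(\log\|w\|)'|\leq\eps$ on $E^0$.
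\end{proof}

Let $V$ be the generator of $\varphi_t$. A variation $w$ of an orbit satisfies $\nabla_tw=\nabla_wV$. Differentiating this equation and using Duhamel's formula gives
\begin{equation}\label{eq:second}
(\nabla_{w_1}D\varphi_t)w_2=\int_0^tD\varphi_{t-\tau}\,\mathcal B(D\varphi_\tau w_1,D\varphi_\tau w_2)\dd\tau,\qquad |\nabla D\varphi_t|\lesssim e^{2|s|}.
\end{equation}
Here $\mathcal B$ is a smooth tensor on $\cX$, formed from $\nabla^2V$ and the curvature of $\nabla$. Put $\theta\coloneqq1/5$. Divergences are taken with respect to $\mu$.

\begin{lemma}\label{lem:holder}
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $\dist(x,x')\leq\rho(x)/K$, then the values of $Z^\pm$ at $x$ and $x'$ differ by at most $K\rho(x)^{-C}\dist(x,x')^\theta$. So do the projections of the splitting.
\item $|\Div Z_t|\leq K\rho^{-C}$ for $t\geq0$, and $\Div Z_t$ converges pointwise on $X$ as $t\to\infty$.
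\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating $D\varphi_tY_t=Y^-\circ\varphi_t$ gives
\begin{equation}\label{eq:nablaY}
\nabla_wY_t=D\varphi_{-t}\bigl(\nabla_{D\varphi_tw}Y^--(\nabla_wD\varphi_t)Y_t\bigr).
\end{equation}
By \eqref{eq:second}, it follows that $|\nabla Z_t|\lesssim e^{3s}$. Also $|\nabla s(t,\cdot)|\lesssim e^s$, since $d\rho$ is bounded.

For (a) we may assume $\dist(x,x')\leq\rho(x)^C/K$, as otherwise the bound is trivial. Choose $t$ with $e^{-4s(t,x)}=\dist(x,x')$. By the bound on $\nabla s$ and a continuity argument, $s(t,\cdot)$ varies by at most one on the segment from $x$ to $x'$. Lemma~\ref{lem:splitting}(c) then gives
\[
|Z^-(x)-Z^-(x')|\lesssim e^{-s}+e^{3s}\dist(x,x')=2\dist(x,x')^{1/4}.
\]
The factor $e^{C\eps s}$ is absorbed by lowering the exponent to $\theta$. The same argument applies to $Z^+$. The projections are covered by their formula in terms of $\Omega$.

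For (b), invariance of $\mu$ gives $\Div Y_t=(\Div Y^-)\circ\varphi_t$. Therefore
\[
\Div Z_t=\kappa_t^{-1}(\Div Y^-)\circ\varphi_t-(\nabla_{Z_t}y_-)(Z_t)-y_-\bigl(\kappa_t^{-2}\nabla_{Y_t}Y_t\bigr).
\]
The first term is $O_*(e^{-s})$. The second is $O(\rho^{-C})$ and converges. By \eqref{eq:second} and \eqref{eq:nablaY},
\[
\kappa_t^{-2}\nabla_{Y_t}Y_t=O_*(e^{-s})-\int_0^tD\varphi_{-\tau}\,\mathcal B(D\varphi_\tau Z_t,D\varphi_\tau Z_t)\dd\tau .
\]
For $\tau\leq t$ the vector $D\varphi_\tau Z_t$ lies in $\cK_1^-$. The integrand is thus at most $K\rho(x)^{-C}e^{-s(\tau,x)/2}$. The integral of this bound over $(0,\infty)$ is at most $K\rho(x)^{-C}$, because $d\tau=ds/\rho(x_\tau)$. Dominated convergence proves (b).
\end{proof}

Let $d^-\coloneqq\lim\Div Z_t$, and define $d^+$ by reversing time. Let $\mathcal H^\pm$ be the closed subspace of those $F\in L^2(\mu)$ for which
\begin{equation}\label{eq:weak}
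\int F\,(Z^\pm\Psi+d^\pm\Psi)\dd\mu=0\qquad\text{for all }\Psi\in C_c^\infty(X).
\end{equation}
Let $\cF$ be the set of real functions $F$ with $|F|\leq1$ such that $F\circ\varphi_t\in\mathcal H^-\cap\mathcal H^+$ for every $t\in\R$.

\begin{lemma}\label{lem:mixing}
If every function in $\cF$ is constant almost everywhere, then $\varphi_t$ is mixing.
\end{lemma}

\begin{proof}
Let $T$ be a weak operator limit of the unitary maps $A\mapsto A\circ\varphi_{t_j}$ on $L^2(\mu)$, where $t_j\to+\infty$. For $A\in C^\infty(\cX)$ and $\Psi\in C_c^\infty(X)$,
\[
\int(A\circ\varphi_t)\Div(\Psi Z_t)\dd\mu=-\int\Psi\,\kappa_t^{-1}\,(Y^-A)\circ\varphi_t\dd\mu\longrightarrow0 .
\]
By Lemma~\ref{lem:holder}(b), $\Div(\Psi Z_t)\to Z^-\Psi+d^-\Psi$ in $L^2$. Hence $\ran T\subset\mathcal H^-$. Reversing time gives $\ran T^*\subset\mathcal H^+$.

The operator $T$ commutes with the flow, and hence with $T^*$. A normal operator has the same kernel as its adjoint, so $\ran T$ and $\ran T^*$ have the same closure. Thus $TA\in\cF$ whenever $A$ is real and $|A|\leq1$. By hypothesis $TA$ is constant, and the constant is $\int A\dd\mu$. So every such limit $T$ is the projection onto the constants, which is mixing.
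\end{proof}

\section{Transport of values along stable curves}\label{sec:transport}

This section contains the main analytic step. It plays the role of the theorem of \cite{BW} that the density points of a set saturated by stable and unstable leaves form a saturated set.

We say that a bounded function $F$ \emph{has the value $c$ at $x$} if the functions $w\mapsto F(\exp_xhw)$ converge to the constant $c$, as distributions on $T_x\cX$, when $h\to0$. This notion is invariant under diffeomorphisms. By Lebesgue's theorem, $F$ has the value $F(x)$ at almost every $x$. For $x,x'\in X$, write $x\sim x'$ if, for all $F\in\cF$ and $c\in\R$, the function $F$ has the value $c$ at $x$ exactly when it has the value $c$ at $x'$. This equivalence relation is preserved by the flow.

Let $F\in\cF$, and let $\Psi$ be a test function on $T_x\cX$ supported in $\{|w|\leq R\}$, where $R\leq\rho(x)/K$. Write \eqref{eq:weak} in exponential coordinates, and apply it to $\Psi$ divided by the density of $\mu$. Now freeze $Z^\pm$ at $x$, using Lemma~\ref{lem:holder}(a). Since $|d^\pm|\leq K\rho^{-C}$ and $\|\Psi\|_{L^1}\leq2R\|\nabla\Psi\|_{L^1}$, we obtain
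\begin{equation}\label{eq:frozen}
\left|\int F(\exp_xw)\,\partial_{Z^\pm(x)}\Psi(w)\dd w\right|\leq K\rho(x)^{-C}R^\theta\|\nabla\Psi\|_{L^1}.
\end{equation}
In particular, every weak-$*$ limit of $F(\exp_xh\,\cdot)$ is constant in the directions $Z^\pm(x)$.

For a smooth compactly supported probability density $\beta$ on $E^0(x)$, define
\[
\langle F\rangle_x(h_-,\beta,h_+;D)\coloneqq\int F\Bigl(\exp_x\bigl((D+h_-\sigma_-)Z^-+w+h_+\sigma_+Z^+\bigr)\Bigr)\chi(\sigma_-)\beta(w)\chi(\sigma_+)\dd\sigma_-\dd w\dd\sigma_+ .
\]
We omit $D$ when it is zero. Let $\beta_h$ be the image of $\beta$ under $w\mapsto hw$. By the preceding paragraph, $F\in\cF$ has the value $c$ at $x$ if and only if
\begin{equation}\label{eq:criterion}
\langle F\rangle_x(h,\beta_h,h)\to c\qquad\text{for every }\beta .
\end{equation}

\begin{lemma}\label{lem:width}
Let $F\in\cF$ and $0<r\leq h_+\leq R\leq\rho(x)/K$. Suppose that $\beta$ is supported in $\{|w|\leq R\}$ and that $\|\nabla\beta\|_{L^1}\leq1/r$. As $h_-\in(0,R]$ and $D\in[-R,R]$ vary, $\langle F\rangle_x(h_-,\beta,h_+;D)$ varies by at most $K\rho(x)^{-C}R^{1+\theta}/r$. The same holds with the stable and unstable directions exchanged.
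\end{lemma}

\begin{proof}
In the linear coordinates given by the splitting, the difference of two of the densities is $\partial_{Z^-}\Psi$. Here $\Psi$ is the product of $\beta$, the density in the unstable variable, and the difference of the two distribution functions in the stable variable. The last factor is bounded by one and supported in $[-2R,2R]$. So $\|\partial_{Z^-}\Psi\|_{L^1}\leq2$, and the other first derivatives have $L^1$ norm at most $KR/r$. Apply \eqref{eq:frozen}.
\end{proof}

A \emph{stable curve} is a compact $C^1$ arc in $X$ that is everywhere tangent to $\R Z^-$. Unstable curves are defined in the same way with $Z^+$.

\begin{proposition}\label{prop:transport}
If $x$ and $x'$ are the endpoints of a stable or an unstable curve, then $x\sim x'$.
\end{proposition}

\begin{proof}
By symmetry we treat a stable curve $\Gamma$. Constants may now depend on $\Gamma$ and on the density $\beta$ below. The derivative of $s(t,\cdot)$ along $\Gamma$ is $\int_0^td\rho(D\varphi_\tau\dot\Gamma)\dd\tau$. By Lemma~\ref{lem:splitting}(b) it is bounded uniformly in $t\geq0$. So all points of $\Gamma$ have the same clock $s=s(t,x)$ up to a bounded error, and $\varphi_t\Gamma$ has length $\lesssim e^{-s}$. Since this curve is tangent to $\R Z^-$, Lemma~\ref{lem:holder}(a) gives, for large $t$,
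\begin{equation}\label{eq:displacement}
\exp_{x_t}^{-1}x_t'=D_tZ^-(x_t)+O_*(e^{-(1+\theta)s}),\qquad |D_t|\lesssim e^{-s}.
\end{equation}

We first identify the central spaces at $x$ and $x'$. Let $\Pi_t$ be parallel transport from $x_t$ to $x'_t$. Let $\Pi_t^0:E^0(x_t)\to E^0(x_t')$ be $\Pi_t$ followed by the projection onto $E^0(x'_t)$. By Lemma~\ref{lem:holder}(a), $\Pi_t^0-\Pi_t=O_*(e^{-\theta s})$ on $E^0(x_t)$. Set
\[
L_t\coloneqq D\varphi_t(x')^{-1}\,\Pi^0_t\,D\varphi_t(x):E^0(x)\to E^0(x').
\]
Suppose that the clock advances by at most one between $t$ and $t'\geq t$. Applying \eqref{eq:second} along $\varphi_t\Gamma$ gives
\[
D\varphi_{t'-t}(x_t')\,\Pi^0_t-\Pi^0_{t'}\,D\varphi_{t'-t}(x_t)=O_*(e^{-\theta s})\qquad\text{on }E^0(x_t).
\]
This difference takes values in $E^0(x'_{t'})$, so Lemma~\ref{lem:splitting}(b) gives $L_{t'}-L_t=O_*(e^{-\theta s})$. Summing, we find that $L_t$ converges to a limit $L$, and
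\begin{equation}\label{eq:holonomy}
D\varphi_t(x')L=\Pi_tD\varphi_t(x)+O_*(e^{-\theta s})\qquad\text{on }E^0(x).
\end{equation}
The same construction with $x$ and $x'$ exchanged yields an inverse of $L$.

Fix $F\in\cF$ and a density $\beta$ on $E^0(x)$, and let $\beta'\coloneqq L_*\beta$. By \eqref{eq:criterion} it suffices to show that
\begin{equation}\label{eq:goal}
\langle F\rangle_x(h,\beta_h,h)-\langle F\rangle_{x'}(h,\beta'_h,h)\to0\qquad\text{as }h\to0 .
\end{equation}
Given $h$, choose $t$ so that
\[
h=e^{-(1+\theta/2)s}.
\]
Write $D\varphi_tZ^\pm(x)=\lambda_\pm Z^\pm(x_t)$ and $F_t\coloneqq F\circ\varphi_{-t}\in\cF$. We shall use the following elementary fact twice. If injective smooth maps tend uniformly to the identity on the support of a continuous compactly supported density, and their Jacobians tend uniformly to one, then the image densities converge to the original one in $L^1$.

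By Lemma~\ref{lem:width} we may make the box at $x$ thin in the unstable direction:
\[
\langle F\rangle_x(h,\beta_h,h)=\langle F\rangle_x(h,\beta_h,h/\lambda_+)+O(h^\theta).
\]
We claim that the flow is almost linear on this thin box up to time $t$. For $\sigma=(\sigma_-,w,\sigma_+)$ in a fixed bounded subset of $\R\times E^0(x)\times\R$, put
\[
\Lambda_0\sigma\coloneqq h\bigl(\sigma_-Z^-+w+\lambda_+^{-1}\sigma_+Z^+\bigr),\qquad \Lambda_\tau\coloneqq D\varphi_\tau\Lambda_0 .
\]
For $0\leq\tau\leq t$, Lemma~\ref{lem:splitting}(b) gives $|\Lambda_\tau|\lesssim h$ and $|\Lambda_\tau^{-1}|\lesssim e^s/h$. Let
\[
W(\tau)\coloneqq\exp_{x_\tau}^{-1}\varphi_\tau(\exp_x\Lambda_0\sigma).
\]
While $W$ is small it satisfies $\nabla_\tau W=\nabla_WV+O(|W|^2)$, uniformly on $\cX$. Hence
\[
\Lambda_\tau^{-1}W(\tau)=\sigma+\int_0^\tau\Lambda_{\tau'}^{-1}\,O\bigl(|W(\tau')|^2\bigr)\dd\tau' .
\]
As long as the integral has norm at most one, we have $|W|\lesssim h$, and the integral is then $O_*(he^s)=O_*(e^{-\theta s/2})$. For small $h$, this bound therefore persists up to time $t$.

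So the injective map $\sigma\mapsto\Lambda_t^{-1}W(t)$ tends uniformly to the identity. Its Jacobian tends to one, because $\varphi_t$ preserves $\mu$. With $\beta^t\coloneqq(D\varphi_t)_*\beta_h$, it follows that
\[
\langle F\rangle_x(h,\beta_h,h/\lambda_+)=\langle F_t\rangle_{x_t}(\lambda_-h,\beta^t,h)+o(1).
\]

The density $\beta^t$ is supported in a ball of radius $\lesssim h$, and $\|\nabla\beta^t\|_{L^1}\lesssim1/h$. Apply Lemma~\ref{lem:width} at $x_t$, with $R\lesssim e^{-s}$ and $1/r\lesssim1/h$. The error is $O_*(e^{-(1+\theta)s}/h)=O_*(e^{-\theta s/2})$. We conclude that
\begin{equation}\label{eq:atx}
\langle F\rangle_x(h,\beta_h,h)=\langle F_t\rangle_{x_t}(h,\beta^t,h;D_t)+o(1).
\end{equation}
The same argument at $x'$, with the same $t$ and no translation, gives
\begin{equation}\label{eq:atxprime}
\langle F\rangle_{x'}(h,\beta'_h,h)=\langle F_t\rangle_{x'_t}\bigl(h,(D\varphi_t)_*\beta_h',h\bigr)+o(1).
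\end{equation}

The right sides of \eqref{eq:atx} and \eqref{eq:atxprime} are averages of $F_t$ against the images of the same density $\chi\otimes\beta\otimes\chi$ under the two maps
\begin{align*}
\sigma&\mapsto\exp_{x_t}\bigl(D_tZ^-+h(\sigma_-Z^-+D\varphi_tw+\sigma_+Z^+)\bigr),\\
\sigma&\mapsto\exp_{x'_t}\bigl(h(\sigma_-Z^-+D\varphi_tLw+\sigma_+Z^+)\bigr).
\end{align*}
Compare these maps in the exponential chart at $x_t$. By \eqref{eq:displacement}, \eqref{eq:holonomy} and Lemma~\ref{lem:holder}(a), they differ in $C^1$ by
\[
O_*\bigl(e^{-(1+\theta)s}+he^{-\theta s}\bigr)=h\,O_*(e^{-\theta s/2}).
\]
In this chart the first map is affine, and its linear part has an inverse of norm $\lesssim1/h$. The transition between the two maps therefore tends to the identity in $C^1$. So the two averages differ by $o(1)$, which proves \eqref{eq:goal}.
\end{proof}

\section{From transport to the main theorem}\label{sec:proof}

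It remains to show that the functions in $\cF$ are constant. Let $\hat\gamma\subset S^*\Sigma$ be the closed orbit over $\gamma$, and let
\[
\cC\coloneqq\hat\gamma\times P .
\]
The flow on this invariant submanifold is given by \eqref{eq:free}. We show that every point is equivalent to a point of $\cC$, that each $F\in\cF$ has a trace on $\cC$, and that the trace is constant.

If the forward geodesic ray of $v$ avoids $\mathcal S$, then by \eqref{eq:free} the forward images of $Y^-(v,z)$ are multiples of $Y^-$. Lemma~\ref{lem:splitting}(a) then gives $Z^-=Y^-$ at $(v,z)$. The same applies to $Z^+$ and backward rays. In particular $Z^\pm=Y^\pm$ on $\cC$.

\begin{lemma}\label{lem:horocycle}
Let $v,v'$ lie on one stable horocycle. Suppose that their forward rays avoid $\mathcal S$ and eventually stay in $\Sigma_0$. Then $(v,z)\sim(v',z)$ for every $z\in P$. The same holds for unstable horocycles and backward rays.
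\end{lemma}

\begin{proof}
Both forward orbits obey \eqref{eq:free}. At time $t$ they have the same component $\Phi_tz$, and their first components are joined by a stable horocyclic arc whose length tends to zero. For large $t$ all forward rays from this arc avoid $O$. The arc, taken at the fixed point $\Phi_tz$ of $P$, is then a stable curve. Apply Proposition~\ref{prop:transport} and the invariance of $\sim$ under the flow.
\end{proof}

\begin{lemma}\label{lem:reach}
If $\delta$ is small enough, every point of $X$ is equivalent to a point of $\cC$.
\end{lemma}

\begin{proof}
Let $\mathcal W\subset S^*\Sigma$ be the union of short open stable horocyclic arcs centred at the points of $\hat\gamma$, so short that all their forward rays stay in $\Sigma_0$. This surface is transverse to $U^+$. By Hedlund's theorem \cite{Hedlund}, the horocycle flow of a closed hyperbolic surface is minimal. Hence every forward orbit of $U^+$ crosses $\mathcal W$. By compactness and transversality, there are $R_1,\eps_1>0$, independent of $\delta$, such that every $C^1$ curve $[0,R_1]\to S^*\Sigma$ with velocity within $\eps_1$ of $U^+$ meets $\mathcal W$.

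Let $x\in X$. By Peano's theorem the continuous field $Z^+$ has an integral curve starting at $x$. Along it the derivative $m$ of $\log\rho$ is bounded, so the curve extends to $[0,R_1]$ inside $X$. By Lemma~\ref{lem:splitting}(a), its projection to $S^*\Sigma$ has velocity $U^++O(\eps)$. For small $\delta$ it therefore reaches $\mathcal W\times P$. Now apply Proposition~\ref{prop:transport} and Lemma~\ref{lem:horocycle}.
\end{proof}

We call $q$ a Lebesgue point of a function $F^0$ on $\cC$, with value $c$, if the mean of $|F^0-c|$ over small balls about $q$ tends to zero.

\begin{lemma}\label{lem:trace}
For each $F\in\cF$ there is $F^0\in L^\infty(\cC)$ with the following property. If $q$ is a Lebesgue point of $F^0$ with value $c$, then $F$ has the value $c$ at $q$.
\end{lemma}

\begin{proof}
The flows of $Y^-$ and $Y^+$ give coordinates $(\sigma_-,\sigma_+,q)$ near $\cC$, with $q\in\cC$. By Lemma~\ref{lem:holder}(a),
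\[
Z^\pm=\partial_{\sigma_\pm}+O\bigl((|\sigma_-|+|\sigma_+|)^\theta\bigr),
\]
locally uniformly in $q$. Let $\chi_h\coloneqq h^{-1}\chi(\cdot/h)$, and put
\[
F^h(q)\coloneqq\iint F(\sigma_-,\sigma_+,q)\chi_h(\sigma_-)\chi_h(\sigma_+)\dd\sigma_-\dd\sigma_+ .
\]
For $h/2\leq h'\leq h$ we can write
\[
\chi_h\otimes\chi_h-\chi_{h'}\otimes\chi_{h'}=\partial_{\sigma_-}\Psi_-+\partial_{\sigma_+}\Psi_+ ,
\]
where $\Psi_\pm$ are supported in $[-h,h]^2$, $\|\Psi_\pm\|_{L^1}=O(h)$ and $\|\nabla\Psi_\pm\|_{L^1}=O(1)$. Let $\beta$ be a test function supported in a fixed compact subset of $\cC$. Applying \eqref{eq:weak} to $\Psi_\pm\otimes\beta$, divided by the density of $\mu$, gives
\[
\left|\int_\cC(F^h-F^{h'})\beta\right|\leq Kh^\theta\bigl(\|\beta\|_{L^1}+h\|\nabla\beta\|_{L^1}\bigr).
\]
Summing over dyadic scales shows that $F^h$ converges weak-$*$ to a function $F^0$, and that the same bound holds for $F^h-F^0$.

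Take for $\beta$ a fixed probability density rescaled to size $h$ about $q$. The bound is then $O(h^\theta)$, so $\int F^h\beta\to c$. By \eqref{eq:frozen}, every weak-$*$ limit of the rescalings of $F$ at $q$ is independent of $\sigma_\pm$. Every such limit therefore equals $c$.
\end{proof}

We now compute the effect of a single square. For $1\leq i\leq I$, let
\[
V^i\coloneqq e^{\psi}(1-|\zeta|^2)^{1/2}\,\nabla f^i\cdot\partial_\zeta ,
\]
a vector field on $P$ tangent to the fibres of $P\to B$.

\begin{lemma}\label{lem:scattering}
There are smooth maps $S_n:P\to P$ with the following properties. For each $z\in P$ there are $v,v'\in\hat\gamma$ with $(v,z)\sim(v',S_nz)$. As $n\to\infty$ through the indices with $f_n=f^i$,
\[
S_n=\mathrm{id}+a_n\ell_n\bigl(V^i+o(1)\bigr)
\]
in $C^1$ on compact subsets of coordinate charts of $P$.
\end{lemma}

\begin{proof}
The reflection $r_2\mapsto-r_2$ is an isometry of $G$ on $Q_n\times B$. So an orbit that enters $Q_n$ along $\gamma_n$ stays over $\gamma_n$. There it satisfies
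\begin{equation}\label{eq:strip}
\dot r_1=e^{-\psi-k_n}(1-|\zeta|^2)^{1/2},\qquad \dot b=\zeta,\qquad \dot\zeta=(1-|\zeta|^2)\nabla_b(\psi+k_n).
\end{equation}
Let $v_n^\pm$ be the unit vectors tangent to $\gamma_n$ at $r_1=\pm\ell_n$. Since $s\to\infty$, the orbit of $(v_n^-,z)$ reaches a point $(v_n^+,z')$ at a finite time $t_n(z)$. Define $S_nz\coloneqq\Phi_{-t_n(z)}z'$.

The backward ray of $v_n^-$ and the forward ray of $v_n^+$ avoid $\mathcal S$ and are asymptotic to $\gamma$. By Lemma~\ref{lem:horocycle}, there are $v^\pm\in\hat\gamma$ with $(v^-,z)\sim(v_n^-,z)$ and $(v_n^+,z')\sim(v^+,z')$. Hence
\[
(v^-,z)\sim(v_n^-,z)=\varphi_{-t_n(z)}(v_n^+,z')\sim\varphi_{-t_n(z)}(v^+,z').
\]
The last point lies in $\hat\gamma\times\{S_nz\}$, which proves the first assertion.

For the second, regard $a=a_n$ and $\ell=\ell_n$ as parameters, and use $\sigma=r_1/\ell\in[-1,1]$ as the independent variable. Then \eqref{eq:strip} becomes
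\[
\frac{dt}{d\sigma}=\frac{\ell\,e^{\psi+a\chi(\sigma)f^i}}{(1-|\zeta|^2)^{1/2}},\qquad
\frac{dz}{d\sigma}=\frac{dt}{d\sigma}\,V_P+a\ell\,\chi(\sigma)e^{a\chi(\sigma)f^i}V^i .
\]
The resulting map $S(a,\ell,z)$ is smooth in all its variables, for $z$ in a compact set and $(a,\ell)$ near $(0,0)$. It equals $z$ when $a=0$ and when $\ell=0$. In the derivative with respect to $\ell$ at $\ell=0$, the term containing $V_P$ is cancelled by $\Phi_{-t_n}$. Thus
\[
\partial_\ell S(a,0,\cdot)=a\Bigl(\int\chi e^{a\chi f^i}\dd\sigma\Bigr)V^i,\qquad \partial_a\partial_\ell S(0,0,\cdot)=V^i .
\]
Taylor's formula gives the stated expansion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The gradient of $u\circ\pi$ is $(0,\nabla u)$. By \eqref{eq:volume}, its divergence is $e^{-2\psi}\Div_B(e^{2\psi}\nabla u)$. This proves (b). Multiplying all the $a_n$ by a small constant, with $\psi=0$, makes $G$ as close to the product metric in $C^\infty$ as we wish.

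For (a), let $F\in\cF$, and let $F^0$ be its trace on $\cC$. We first show that $F^0$ does not depend on the position along $\hat\gamma$. Use the upper half-plane model with $\xi^-=0$ and $\xi^+=\infty$. Start from the upward unit vector at height $y$ on this axis. Move along an unstable, a stable, an unstable and a stable horocycle, in this order, to the geodesics with endpoints
\[
(0,\eta_n),\qquad(\eta^-,\eta_n),\qquad(\eta^-,\infty),\qquad(0,\infty).
\]
All four lie in $\mathcal D^+$, so Lemma~\ref{lem:horocycle} applies to each move. Two horocycles based at finite points are tangent exactly when the product of their Euclidean diameters is the squared distance between the base points. It follows that the path ends at height $y(1-\eta^-/\eta_n)^2$.

Each point of $\cC$ is thus equivalent to its translate along $\hat\gamma$ by $2\log|1-\eta^-/\eta_n|$, with the same $z$. These numbers tend to zero and are non-zero for large $n$. By Lemma~\ref{lem:trace}, $F^0$ is invariant almost everywhere under all these translations. Hence $F^0=F^0(z)$.

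If $z$ is a Lebesgue point of this function on $P$, then every point of $\hat\gamma\times\{z\}$ is a Lebesgue point on $\cC$. On a relatively compact open subset of $P$, the map $S_n$ is a diffeomorphism onto its image for large $n$. Lemmas~\ref{lem:trace} and~\ref{lem:scattering} therefore give $F^0\circ S_n=F^0$ almost everywhere on that subset. For a test function $\beta$ in a chart of $P$, this means that
\[
\int F^0\,\bigl((\beta\circ S_n^{-1})\,|\det DS_n^{-1}|-\beta\bigr)\dd z=0 .
\]
Divide by $a_n\ell_n\neq0$, and let $n\to\infty$ through the indices with $f_n=f^i$. We obtain $V^iF^0=0$ in the sense of distributions, for every $i$. Over an open subset of $B$ of full measure, the fields $V^i$ span the tangent spaces of the fibres of $P\to B$. These fibres are connected, so $F^0$ depends only on $b$.

The same conclusion applies to $F\circ\varphi_t\in\cF$, whose trace is $F^0\circ\Phi_t$. Differentiating at $t=0$ shows that the distribution $V_PF^0=\langle\nabla F^0(b),\zeta\rangle$ is independent of $\zeta$. Hence $\nabla F^0=0$, and $F^0$ equals a constant $c$.

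By Lemma~\ref{lem:trace}, $F$ has the value $c$ at every point of $\cC$. By Lemma~\ref{lem:reach}, it has the value $c$ at every point of $X$. So $F=c$ almost everywhere, and Lemma~\ref{lem:mixing} shows that the flow is mixing.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (a), take $B=(\R/2\pi\mathbb Z)^{d-2}$, $\psi=0$ and $u_n=e^{inb_1}$. The semiclassical measure is the volume of $M$, lifted to the graph of $db_1$. This graph lies in the null set $\{\rho=0\}$.

For (b), take the same $B$ and a small non-constant function $\psi=\psi(b_1)$. By Theorem~\ref{thm:main}(b), $e^{-\psi}u(b_1)$ is an eigenfunction whenever $u$ is a periodic solution of
\[
-u''+\bigl(\psi''+(\psi')^2\bigr)u=\lambda^2u .
\]
Variation of constants shows that a real normalized solution differs from a combination of $\cos\lambda b_1$ and $\sin\lambda b_1$ by $O(\lambda^{-1})$ on $[0,2\pi]$. So $u^2$ tends weakly to a constant. The mass of the eigenfunctions then converges to a multiple of $e^{-2\psi}\dvol_G$, which differs from $\dvol_G$.

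For (c), take $B=S^{d-2}$ and $\psi=0$. By \eqref{eq:volume}, lifting preserves normalized $L^2$ norms. The spherical harmonics of degree $n$ have eigenvalue $n(n+d-3)$ and form a space of dimension comparable to $n^{d-3}$. The normalized zonal harmonic has sup norm comparable to $n^{(d-3)/2}$. The normalized highest-weight harmonics concentrate on a great circle $S^1$, so their lifts concentrate on $\Sigma\times S^1$.

For (d), take $B=S^2\times(\R/2\pi\mathbb Z)^{d-4}$ and $\psi=0$. In every odd degree there is a spherical harmonic on $S^2$ with exactly two nodal domains \cite{Lewy}. Its lift also has two, because the fibres are connected.

Finally, take $B=\R/2\pi\mathbb Z$, $\psi=0$ and $f_n=\cos b$ for all $n$. Then $b\mapsto-b$ is an isometry of $G$. The billiard flow on $\Sigma\times[0,\pi]$ is the quotient of the geodesic flow by this isometry, so it is mixing. The functions $\sin(nb)$ are eigenfunctions and vanish on both walls.
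\end{proof}

\begin{remark}
The theorem does not decide whether every Bunimovich stadium fails QUE. The construction has no two-dimensional version: minimal fibres of dimension one are geodesics, and the speed along totally geodesic fibres is a first integral. Nor are our metrics negatively curved, so they do not contradict the conjecture of Rudnick and Sarnak.
\end{remark}

\end{document}
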